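# Local Algebras and Thermal States without Cut-offs in 2+1 Space-time Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Euclidean field theory on flat tori, with transfer matrices and a $\phi$-bound, determines a single Poincaré covariant net of local von Neumann algebras. The thermodynamic limits of its Gibbs states are locally normal KMS states on this net and, at zero temperature, Poincaré invariant vacua. The hypotheses are verified for the $\phi^4_3$ model with any number of components and at any coupling.

**Contents.** 1 Introduction. 2 Euclidean theories on flat tori. 3 Quantum fields on a spatial torus. 4 Reflection bounds. 5 The thermodynamic limit. 6 Lorentz invariance of the vacuum. 7 Construction of the $\phi^4_3$ model on flat tori. A Quoted results.

## 1 Introduction

In a quantum field theory, one algebra of local observables with one time evolution should carry the equilibrium states of every temperature. Gérard and Jäkel [GeJ], building on Høegh-Krohn [H-K] and on Klein and Landau [KL], proved this for the $P(\phi)_2$ model. As in [GJ], their local algebras are those of the free field, and their dynamics comes from Trotter's formula. Both tools are lost in 2+1 dimensions, where the renormalized Hamiltonian does not act on Fock space even in finite volume [G, EO].

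The Wightman axioms for $\phi^4_3$ were proved at weak coupling in [FO, MS]. Extensions to strong coupling, such as [SS], use correlation inequalities or the Lee–Yang theorem, and so restrict the number of components. Given the Wightman axioms, $\phi$-bounds yield local algebras in the vacuum sector [DF]. Stochastic quantization produces infinite volume measures at any coupling, with translation invariance in [GH] and rotation invariance in [AK], and it gives both at weak coupling [DHYZ]. The Hamiltonian on a torus is studied in [BGu]. In the axiomatic setting, locally normal KMS states follow from a nuclearity hypothesis [BJ], but that construction does not identify them with limits of periodic Gibbs states.

We extend the picture of [GeJ] to 2+1 dimensions. Let $V$ be a positive convex quartic form on $\mathbb R^N$, for example $\lambda|\phi|^4$, and let the mass matrix be arbitrary. For the corresponding $\phi^4_3$ model we prove the following.

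- The von Neumann algebra generated by the fields in a bounded space-time region $\mathcal O$ is the same for all sufficiently large spatial tori. These algebras form a local net $\mathcal A(\mathcal O)$ on Minkowski space, on which the Poincaré group acts (Theorem 5.1).
- For every $\beta>0$ the periodic Gibbs states converge along subsequences to *locally normal* $\beta$-KMS states on this net (Theorem 5.2).
- Every zero temperature limit taken along cubic Euclidean tori is a *Poincaré invariant vacuum* satisfying the spectrum condition (Theorem 6.1).

As far as we know, the first two statements are new at every coupling, and the third is new for general $N$ at strong coupling. No cluster expansion or correlation inequality is used. In fact the three theorems hold in any dimension for every theory satisfying Definition 2.1, and that definition refers to finite volumes only.

We do not prove uniqueness of the limit states or the time-slice axiom. Local normality refers to the Hilbert spaces of the tori, which take over the role of Fock space. We show that it implies local quasi-equivalence with the vacuum if the fields on a torus generate a factor, but we do not verify this last condition for $\phi^4_3$.

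Here are the main ideas. Høegh-Krohn exchanged the two sides of a Euclidean rectangle. A flat torus has a transfer matrix in *every* rational direction, and three of these directions make the partition function holomorphic in the metric. This gives a spectrum condition on the torus, and then local commutativity.

Next, let a polynomial $F$ be supported in a slab of width $\ell$, and let $K(F)$ be its operator for the transfer matrix across the slab. On a torus of length $L$ its unnormalized expectation obeys
$$|{\rm Tr}(K(F)\,e^{-(L-\ell)H})|\le \|e^{-(L-\ell)H}\|_2\,\|K(F)\|_2 .\tag{1.1}$$
Here $\|K(F)\|_2^2$ is the expectation of $F$ times its mirror image on the torus of length $2\ell$. By local commutativity, (1.1) can be continued to real times. It then says that the Gibbs state of one torus is normal on the local algebras of another. Shearing the torus by an imaginary angle gives the same conclusion for Lorentz boosts.

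Finally, in infinite volume the $n$-point function turns out to contain only angular momenta $k\in4\mathbb Z$ with $|k|\le n$. Logarithmic convexity of moments then forces $k=0$.

Several ingredients have precedents. Holomorphy in the metric is a postulate of Kontsevich and Segal [KS], and the spectrum condition for $P(\phi)_2$ on a circle is due to [HO]. We use the chessboard method of [FILS], and Glaser's observation [Gla] that positivity survives analytic continuation. Real-time consequences of spatial reflection positivity are discussed in [Ca, La]. Section 6 is related to the finite covariance theorem of [BEG] and to the convexity argument of [Na]. Section 7 adapts the variational method of Barashkov and Gubinelli [BG].

### 1.1 Content of this paper

Section 2 states the hypotheses. In Section 3 we derive the spectrum condition and local commutativity on a fixed torus. Section 4 contains the reflection bounds and their continuation to real times. The net and its thermal states are constructed in Section 5, and the vacuum is treated in Section 6. The ultraviolet problem is postponed to Section 7. Three results from the literature are stated in Appendix A.

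## 2 Euclidean theories on flat tori

In this section we describe the finite volume input. We write the formulas for one scalar field; several components only add an index.

Points of $\mathbb R^d$, $d\ge2$, are $x=(x^0,\mathbf x)$. A *Euclidean polynomial* is a polynomial in commuting symbols $\phi(f)$, linear in $f\in C_0^\infty(\mathbb R^d)$. Test functions act on a torus through their periodization. For operators, $\|\cdot\|_p$ is the Schatten norm.

**Definition 2.1.** A *toroidal theory* assigns to each lattice $\Gamma\subset\mathbb R^d$ a linear functional $S_\Gamma$ on Euclidean polynomials, given in degree $n$ by a distribution on $(\mathbb R^d/\Gamma)^n$, with the following properties.

(i) $S_\Gamma$ is translation invariant, and $S_{R\Gamma}(RF)=S_\Gamma(F)$ for $R\in O(d)$.

(ii) For each lattice $\Sigma\subset\mathbb R^{d-1}$ there are a Hilbert space $\mathcal H_\Sigma\neq0$ and commuting selfadjoint operators $H,P_1,\dots,P_{d-1}$ with ${\rm Tr}\,e^{-\beta H}<\infty$ for all $\beta>0$. There are operators $\phi(h)$, linear in $h\in L^2(\mathbb R^{d-1}/\Sigma)$ and symmetric for real $h$, such that
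$$e^{-i\mathbf xP}\phi(h)e^{i\mathbf xP}=\phi(h(\cdot-\mathbf x)),\qquad \|\phi(h)\hat H^{-1/2}\|\le C_\Sigma\|h\|_2,$$
where $\hat H:=H-\inf\sigma(H)+1$.

(iii) Let $\Gamma=\Sigma+\mathbb Zy$, and let $F=\phi(f_1)\cdots\phi(f_n)$ be supported in $0<x^0<a$, where $a\le y^0$. With $T(x):=e^{-x^0H-i\mathbf xP}$,
$$S_\Gamma(F)={\rm Tr}\big(K(F)\,T(y-ae_0)\big),\tag{2.1}$$
$$K(F):=\sum_{\pi\in\mathfrak S_n}\ \int\limits_{0<\tau_1<\dots<\tau_n<a}e^{-\tau_1H}\phi(f_{\pi1}(\tau_1,\cdot))e^{-(\tau_2-\tau_1)H}\cdots\phi(f_{\pi n}(\tau_n,\cdot))e^{-(a-\tau_n)H}\,d\tau.\tag{2.2}$$

We set $Z_\Gamma:=S_\Gamma(1)$. Property (ii) gives
$$\|\phi(h)e^{-\tau H}\|_{a/\tau}\le C\tau^{-1/2}\|h\|_2,\qquad 0<\tau\le a.\tag{2.3}$$
By Hölder's inequality, (2.2) therefore converges absolutely in trace norm.

Because of (i), formula (2.1) is available with the normal $e$ of any lattice hyperplane in place of $e_0$. We call this the *$e$-channel*. A lattice is *rectangular* if it is generated by vectors along the coordinate axes.

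## 3 Quantum fields on a spatial torus

Throughout this section $\Sigma$ is rectangular.

### 3.1 The spectrum condition

**Proposition 3.1.** ${\rm Tr}\,e^{-aH+bP_j}<\infty$ whenever $|b|<a$.

**Proof.** Let $j=1$ and $\Sigma=L\mathbb Ze_1\oplus\Sigma_\perp$. Denote by $Z(g)$ the partition function of the orthogonal sum of $\Sigma_\perp$ and a planar lattice with Gram matrix $g$. Fix a rational $r>0$ and write
$$g=\lambda_0n_0n_0^T+\lambda_+n_+n_+^T+\lambda_-n_-n_-^T,\qquad n_0=(1,0),\quad n_\pm=(r,\pm1).$$

Keep two of the $\lambda$'s positive and fixed, and vary the third, $\lambda_k$. The covector $n_k$ annihilates a primitive integer vector $v$, which we complete to a basis $(v',v)$ of $\mathbb Z^2$. Then $g(v,v)$ and $g(v,v')$ do not depend on $\lambda_k$. The component of $v'$ orthogonal to $v$ has length $(c+c'\lambda_k)^{1/2}$ with $c,c'>0$. In the channel normal to $v$ and $\Sigma_\perp$ we thus have
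$$Z(g)={\rm Tr}\,\exp\big(-(c+c'\lambda_k)^{1/2}H'-ic''P'\big),$$
with $H',P',c''$ independent of $\lambda_k$. This is holomorphic in $\lambda_k\in\mathbb C\setminus(-\infty,0]$. By Theorem A.1, $Z$ extends holomorphically to $\sum_k|\arg\lambda_k|<\pi$.

The lattice generated by $(a,b)$ and $(0,L)$ corresponds to
$$\lambda_\pm=\tfrac12(L^2\pm bL/r),\qquad\lambda_0=a^2+b^2-r^2L^2 .$$
For imaginary $b$ with $|b|^2<a^2-r^2L^2$ we have $\lambda_0>0$ and $|\arg\lambda_\pm|<\pi/2$. So the positive definite function $b\mapsto{\rm Tr}\,e^{-aH-ibP_1}$ continues analytically along this segment. Apply Theorem A.2 and let $r\to0$. $\Box$

It follows that $|P|\le C\hat H$. Moreover $H^kT(z)$ is holomorphic in trace norm, for every $k$, on the convex tube
$$\mathcal T:=\Big\{z\in\mathbb C^d\ \Big|\ {\rm Re}\,z^0>\sum_{j\ge1}|{\rm Im}\,z^j|\Big\}.$$
Between vectors with $\hat H\le E$, only Fourier modes of $h$ with $|p|\le CE$ contribute to $\phi(h)$. Hence the field $\phi$ at the origin exists as a form, and $\hat H^{-d}\phi\hat H^{-d}$ is bounded. The function
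$$\mathcal W(z_1,\dots,z_n;y):={\rm Tr}\big(\phi T(z_2-z_1)\,\phi T(z_3-z_2)\cdots\phi T(y+z_1-z_n)\big)\tag{3.1}$$
is holomorphic when all arguments of $T$ lie in $\mathcal T$. At real points it is the kernel of $S_{\Sigma+\mathbb Zy}$. The Minkowski point $(t,\mathbf x)$ corresponds to $z=(-it,\mathbf x)$.

### 3.2 Real-time fields

For $f\in C_0^\infty$ on Minkowski space let $\phi(f):=\int e^{itH}\phi(f(t,\cdot))e^{-itH}dt$. Since $[H,\phi(f)]=i\phi(\partial_tf)$, these operators map $C^\infty(H)$ into itself, continuously in $f$. Noncommutative polynomials in them are called *real-time polynomials*.

Let $\mathcal G$ be the space of real compactly supported functions with $\|\partial^\alpha f\|_\infty\le C^{|\alpha|+1}|\alpha|!^{3/2}$ for some $C$. It is Poincaré invariant and contains partitions of unity.

**Lemma 3.2.** Given $f_1,\dots,f_k\in\mathcal G$ and $\delta>0$, there is $C$ such that
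$$\|\phi(f_{i_1})\cdots\phi(f_{i_n})e^{-\delta H}\|\le C^{n}n^{3n/4}\qquad\text{for all }n\ge1 .$$

**Proof.** We have $\|\phi(\partial_t^pf_i)\hat H^{-1/2}\|\le c^{p+1}p!^{3/2}$. Put $\mu=2cn^{3/2}$ and $A=\hat H+\mu$. For $q\le n$, commuting $A^q$ to the right gives
$$\|A^q\phi(f_i)A^{-q-1}\|\le\sum_{p\le q}\binom qp c^{p+1}p!^{3/2}\mu^{-p-1/2}\le2c\mu^{-1/2}.$$
Multiply these bounds for $q=0,\dots,n-1$ and use $\|A^ne^{-\delta H}\|\le C(\mu+n/\delta)^n$. $\Box$

The ranges of the operators in Lemma 3.2 span an invariant domain of entire vectors. So $\phi(f)$ is essentially selfadjoint for $f\in\mathcal G$. A product of unitaries $e^{i\phi(f)}$, multiplied on the right by $e^{-\delta H}$, equals its absolutely convergent power series.

### 3.3 Local commutativity

**Proposition 3.3.** Let $L_j$ be the $j$-th side of $\Sigma$. Suppose that $|t-t'|<{\rm dist}(x^j-x'^j,L_j\mathbb Z)$ on ${\rm supp}f\times{\rm supp}f'$. Then $[\phi(f),\phi(f')]=0$. If $f,f'\in\mathcal G$, the corresponding unitaries commute.

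**Proof.** By a partition of unity we may assume that $f$ and $f'$ are supported near two Minkowski points $x_1,x_2$. We may take $0<x_2^j-x_1^j<L_j$. Choose $x_3,x_4$ at the same time as $x_2$, with $j$-th coordinates slightly and successively larger.

For $\Gamma=\Sigma+\mathbb Z\beta e_0$, the four points lie in the domain of the function (3.1) of the $e_j$-channel. They remain there after arbitrary Euclidean time shifts. This domain meets the domain of (3.1) in the $e_0$-channel, for any ordering of the points, in a convex open set containing real points. The two functions agree at these real points, hence on the whole intersection.

The orderings $(1,2,3,4)$ and $(2,1,3,4)$ therefore have the same boundary value when the Euclidean times of $x_1$ and $x_2$ coincide. With $D=[\phi(f),\phi(f')]$ this reads
$${\rm Tr}\big(De^{-H}\phi(x_3)e^{-\delta H}\phi(x_4)e^{-H}\big)=0,\qquad\delta>0,$$
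for $(x_3,x_4)$ in an open set. The left side is real analytic, so it vanishes for all $x_3,x_4$. Smearing and letting $\delta\to0$ gives ${\rm Tr}(De^{-H}D^*e^{-H})=0$, so $D=0$. The last assertion follows from the power series. $\Box$

## 4 Reflection bounds

In this section different tori are compared with one reference torus. Fix $\ell_0,\ell>0$, set $\ell_j=\ell$ for $j\ge1$, and let
$$\mathcal B:=(0,\ell_0)\times(-\ell/2,\ell/2)^{d-1}.$$
The reference lattice $\Gamma_0$ is rectangular with sides $2\ell_j$.

### 4.1 Euclidean bounds

Let $\theta_j$ be the antilinear automorphism of Euclidean polynomials induced by reflection in the upper face of $\mathcal B$ normal to $e_j$. Suppose that $F$ is supported between the hyperplanes containing the two faces normal to $e_j$. Write $K_j(F)$ for the operator (2.2) of this slab in the $e_j$-channel.

The operator of $\theta_jF$ in the next slab is $K_j(F)^*$. Let $n$ be even, and let $F^{[n]}$ be the product of $n$ successive mirror images of $F$. On a rectangular torus with $j$-th side $n\ell_j$ we then have
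$$S_\Gamma(F^{[n]})=\|K_j(F)\|_n^n .\tag{4.1}$$
For $F$ supported in $\mathcal B$ define
$$\nu(F):=S_{\Gamma_0}\Big(\prod_{\sigma\subset\{0,\dots,d-1\}}\theta_\sigma F\Big)^{1/2^d},\qquad\theta_\sigma:=\prod_{j\in\sigma}\theta_j .$$

**Proposition 4.1.** Let $\Gamma$ be rectangular with sides $L_j$, and let $F$ be supported in $\mathcal B$.

(i) If $L_j>\ell_j$ for all $j$, then $|S_\Gamma(F)|\le C_\Gamma\,\nu(F)$.

(ii) If $L_j=n_j\ell_j$ with all $n_j$ even, then for each $j$
$$|S_\Gamma(F)|/Z_\Gamma\le Z_\Gamma^{-1/n_j}\|K_j(F)\|_{n_j}\le C\nu(F),$$
where $C$ depends on $\mathcal B$ but not on the $n_j$.

**Proof.** (i) Inequality (1.1) and identity (4.1) replace the side $L_j$ by $2\ell_j$ and $F$ by $F\,\theta_jF$, at the cost of a constant and a square root. Do this for each $j$ in turn.

(ii) The first inequality is Hölder's. By (4.1) its right side equals $(S_\Gamma(F^{[n_j]})/Z_\Gamma)^{1/n_j}$. Repeating the step in the other directions bounds this by $(S_\Gamma(F^{\rm all})/Z_\Gamma)^{1/|n|}$. Here $F^{\rm all}$ fills the torus with $|n|=\prod n_j$ mirror images. Using (4.1) and $\|K\|_{n_j}\le\|K\|_2$ in each direction gives $S_\Gamma(F^{\rm all})^{1/|n|}\le\nu(F)$.

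It remains to show that $\log Z_\Gamma\ge-C|n|$. Monotonicity of Schatten norms gives $\log Z\le C|n|$ for all positive integers $n_j$. Since $\log Z$ is convex in each side,
$$\log Z\ge(n_j-1)\log Z|_{n_j=2}-(n_j-2)\log Z|_{n_j=1}.$$
The last term is controlled by the upper bound. After $d$ such steps we arrive at $Z_{\Gamma_0}$. $\Box$

A Euclidean polynomial is *time-separated* if in each of its monomials the test functions have disjoint supports in $x^0$. Let $R_\alpha$ be the rotation
$$(x^0,x^1)\mapsto(x^0\cos\alpha-x^1\sin\alpha,\ x^0\sin\alpha+x^1\cos\alpha).$$
On Minkowski points $R_{is}$ acts as the boost $\Lambda_s$. Moreover $T(\tau R_{is}e_0)=e^{-\tau H_s}$, where $H_s:=H\cosh s-P_1\sinh s$.

For $\Sigma=(2\ell\mathbb Z)^{d-1}$ and a time-separated monomial $F$ in $\mathcal B$, with its factors in time order, set
$$S^\alpha(F):=\int\prod_jf_j(x_j)\,\mathcal W(R_\alpha x_1,\dots,R_\alpha x_n;2\ell_0R_\alpha e_0)\,dx .$$
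If $x$ is real and $x^0>0$, then $R_{is}x\in\mathcal T$. Hence $S^\alpha(F)$ is holomorphic near the imaginary axis.

**Proposition 4.2.** If $|s|<\log2$, then $|S^{is}(F)|\le C_s\,\nu(F)$ for all time-separated $F$ supported in $\mathcal B$.

**Proof.** Let $\Gamma_\alpha$ be obtained from $\Gamma_0$ by replacing the generator $2\ell e_1$ with $y_\alpha=2\ell R_{-\alpha}e_1$. For small real $\alpha$, rotation covariance and the $e_1$-channel give
$$S^\alpha(F)=S_{\Gamma_\alpha}(F)={\rm Tr}\big(K_1(F)\,T'(y_\alpha-\ell e_1)\big).$$
Here $T'$ is the translation operator of that channel, and its Hilbert space does not depend on $\alpha$.

By Proposition 3.1 the right side is holomorphic near $\alpha=is$ as long as $2\cosh s-1>2|\sinh s|$, that is, for $|s|<\log2$. The identity persists there, so $|S^{is}(F)|\le C_s\|K_1(F)\|_2$. Now continue as in Proposition 4.1 (i). $\Box$

### 4.2 Continuation to real times

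Let $\mathcal O_\ell:=(-\ell/4,\ell/4)^d$ in Minkowski space. Fix finitely many strings $(h_1,\dots,h_n)$ of real test functions on $(-\ell/4,\ell/4)^{d-1}$. To each string attach a copy of
$$\{z\in\mathbb C^n\mid0<{\rm Re}\,z_1<\dots<{\rm Re}\,z_n<\ell_0,\ |{\rm Im}\,z_j|<\ell/4\},$$
and let $\mathcal D$ be the disjoint union of these sets. A point of $\mathcal D$ stands for the product of the fields $\phi(h_j)$ at the complex times $z_j$. A compactly supported complex measure on $\mathcal D$ stands for the corresponding superposition.

Measures on the real points with smooth product densities are time-separated Euclidean monomials. A real-time monomial $X=\prod\phi(g_j\otimes h_j)$ supported in $\mathcal O_\ell$ is regarded as the limit, as $\varepsilon\downarrow0$, of the measures
$$X^\varepsilon:=\int\prod_jg_j(t_j)\,\delta_{(\ell_0/2+j\varepsilon-it_j)_j}\,dt .$$

Call a form in several measures *analytic* if it has two properties. First, it is obtained by integrating a function which is holomorphic in the linear arguments and antiholomorphic in the antilinear ones. Second, it has a joint limit when some of its arguments $X^\varepsilon$ tend to $X$.

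The linear forms in Propositions 4.1 and 4.2 are analytic. Their values at $X$ are ${\rm Tr}(e^{-L_0H}X)$ and ${\rm Tr}(e^{-2\ell_0H_s}\Lambda_sX)$, where $\Lambda_s$ acts on the test functions.

For $\sigma\subset\{1,\dots,d-1\}$ let $\iota_\sigma$ be the automorphism of real-time polynomials which reflects the coordinates in $\sigma$ as $\theta_\sigma$ does. If $|\sigma|$ is odd, it also reverses $t$ and is antilinear.

**Lemma 4.3.** (i) The form in $2^d$ arguments which defines $\nu^{2^d}$ is analytic. On the reference torus,
$$\nu(X)^{2^d}={\rm Tr}\big(e^{-\ell_0H}\tilde Xe^{-\ell_0H}\tilde X^*\big),\qquad\tilde X:=\prod_{\sigma\subset\{1,\dots,d-1\}}\iota_\sigma X .\tag{4.2}$$

(ii) Let $\xi$ be the sum of a measure and a real-time polynomial, and let finitely many analytic forms be given. There are time-separated Euclidean polynomials $F_m$ such that the forms converge when $\xi$ is replaced by $F_m$ in any of the arguments. In particular $\nu(F_m-\xi)\to0$, and inequalities between analytic forms extend from Euclidean polynomials to all such $\xi$.

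**Proof.** (i) Use the $e_0$-channel, ordering the fields of all $2^d$ copies by the real parts of their times. This defines the required function wherever these real parts are distinct.

Now smear in the imaginary parts. The result is smooth in the real parts up to the boundary of each ordering chamber, because smeared fields preserve $C^\infty(H)$. Two fields which meet on a wall belong to different spatial mirror images. Their distance in some coordinate exceeds $\ell/2$, while their real times differ by less than $\ell/2$. They commute by Proposition 3.3.

So the smeared function is continuous across the walls. It therefore defines a distribution which satisfies the Cauchy–Riemann equations everywhere, and such a distribution is a holomorphic function. The same continuity gives the limits $X^\varepsilon\to X$.

A spatial reflection $\theta_j$ sends $z$ to $\bar z$. The reflection $\theta_0$ sends $z$ to $2\ell_0-\bar z$ and reverses the order of the factors. This gives (4.2).

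(ii) By the second defining property, it suffices to treat a measure $\xi$. Choose $\mathcal D'$ relatively compact in $\mathcal D$, containing ${\rm supp}\,\xi$, with convex components that meet the real points. All the given functions are bounded on powers of $\mathcal D'$. The forms are therefore continuous on the dual of the Bergman space of $\mathcal D'$. Time-separated polynomials are dense in this dual, since a holomorphic function which vanishes at the real points is zero. $\Box$

Let $\mathcal F(\mathcal O)$ be the $*$-algebra freely generated by unitaries $w(f)$, where $f\in\mathcal G$ is supported in $\mathcal O$. Let $\pi_L$ be its representation $w(f)\mapsto e^{i\phi(f)}$ on the cubic spatial torus of side $L$, and let $\omega_{\beta,L}$ be the Gibbs state on that torus.

**Theorem 4.4** (Comparison of tori). Let $\eta$ be one of the following functionals on $\mathcal F(\mathcal O_\ell)$:

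(a) $\omega_{\beta,L}\circ\pi_L$, with $L>\ell$ and $\beta>\ell_0$;

(b) $X\mapsto{\rm Tr}(e^{-2\ell_0H_s}\pi_{2\ell}(\Lambda_sX))$, with $|s|<\log2$.

Then, with $\vartheta=2^{1-d}$,
$$|\eta(X)|\le C\,\|\pi_{2\ell}(X)\|^{1-\vartheta}\,\|\pi_{2\ell}(X)e^{-\ell_0H/2}\|_2^{\vartheta}.\tag{4.3}$$
In case (a) the constant is uniform in $\beta\in2\ell_0\mathbb N$ and $L\in2\ell\mathbb N$.

**Proof.** Propositions 4.1 and 4.2 and Lemma 4.3 give
$$|\eta(X)|\le C\nu(X)\tag{4.4}$$
for real-time polynomials in $\mathcal O_\ell$. This holds first for product test functions, and then for all test functions by continuity. By Lemma 3.2 we may sum the power series on both sides, so (4.2) and (4.4) hold on $\mathcal F(\mathcal O_\ell)$.

Taking adjoints in (2.1) and using Definition 2.1 (i), we see that $S_{\Gamma_0}(\theta_\sigma F)$ equals $S_{\Gamma_0}(F)$ or its complex conjugate. By continuation, $X^*X$ and $\iota_\sigma(X^*X)$ have the same moments in the Gibbs state of the reference torus. That state is faithful, so $\|\pi_{2\ell}(\iota_\sigma X)\|=\|\pi_{2\ell}(X)\|$. Estimating all factors of $\tilde X$ except $X$ in operator norm gives (4.3). $\Box$

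## 5 The thermodynamic limit

We first construct the observables and their symmetries, and then the states.

### 5.1 The net of local algebras

For bounded open $\mathcal O$ set $\mathcal A_L(\mathcal O):=\pi_L(\mathcal F(\mathcal O))''$.

**Theorem 5.1** (Existence of the net). In every toroidal theory the following holds.

(i) If $\mathcal O\subset(-r,r)^d$ and $L,L'\ge8r$, then $\pi_L(X)\mapsto\pi_{L'}(X)$ extends to an isomorphism $\mathcal A_L(\mathcal O)\to\mathcal A_{L'}(\mathcal O)$.

Denote the common von Neumann algebra by $\mathcal A(\mathcal O)$, and the $C^*$-inductive limit of these algebras by $\mathcal A$.

(ii) The proper orthochronous Poincaré group acts on $\mathcal A$ by automorphisms $\alpha_g$ with
$$\alpha_g(e^{i\phi(f)})=e^{i\phi(f\circ g^{-1})},\qquad\alpha_g\mathcal A(\mathcal O)=\mathcal A(g\mathcal O).$$

(iii) Algebras of spacelike separated regions commute.

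**Proof.** Each functional in Theorem 4.4 has the form $\eta=\omega'\circ\pi'$. Here $\pi'$ is a representation, and $\omega'$ is given by a positive trace class operator with trivial kernel. Write $\pi=\pi_{2\ell}$.

Apply (4.3) to $(X^*X)^k$, take $2k$-th roots and let $k\to\infty$. Since $\omega'$ is faithful, we get $\|\pi'(X)\|\le\|\pi(X)\|$. Hence $\pi'=\rho\circ\pi$ for a homomorphism $\rho$ of $C^*$-algebras.

By (4.3), $\omega'\circ\rho$ is strongly continuous on the unit ball, so it has a normal extension to the weak closure. Its GNS representation is quasi-equivalent to $\rho$, again because $\omega'$ is faithful. Thus $\rho$ extends to a normal homomorphism.

(i) Case (a) gives a normal homomorphism $\mathcal A_L(\mathcal O)\to\mathcal A_{L'}(\mathcal O)$ whenever $L\ge8r$ and $L'>L/2$. If $\frac12<L'/L<2$, it has a normal inverse. The general case follows in finitely many steps.

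(ii) Translations are unitarily implemented on each torus. Case (b), applied to $\pm s$ on a large torus, gives the small boosts along any coordinate axis. All these maps are normal and are determined by their action on the generators. So they are compatible with the inclusions and with composition. The small boosts along the axes generate the proper orthochronous Lorentz group.

(iii) By Trotter's formula, $\mathcal A(\mathcal O)$ is generated by the algebras of arbitrarily small subregions. Small neighbourhoods of two spacelike separated points can be mapped, by a Lorentz transformation, to a pair covered by Proposition 3.3. $\Box$

We write $\tau_t$ for the time translations. For fixed $t$ and local $A$, the element $\tau_t(A)$ is given by the Hamiltonian of any sufficiently large torus.

### 5.2 Existence of the limiting states

From now on $L\to\infty$ through powers of $2$. By Theorem 5.1, $\omega_{\beta,L}$ is a state on any given $\mathcal A(\mathcal O)$ once $L$ is large.

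**Theorem 5.2** (Existence of thermal states). Let $0<\beta\le\infty$, and read $\omega_{\infty,L}$ as $\omega_{L,L}$. Every subsequence of $(\omega_{\beta,L})_L$ has a further subsequence which converges on all local algebras. Every limit $\omega_\beta$ has the following properties.

(i) It is locally normal and invariant under space-time translations.

(ii) It is a $(\tau,\beta)$-KMS state if $\beta<\infty$, and a ground state if $\beta=\infty$.

(iii) If the fields generate a factor on every large cubic torus, the GNS representation of $\omega_\beta$ is faithful. In that case all the limit states are locally quasi-equivalent.

**Proof.** (i) Take $\ell$ dyadic, with $\ell_0=\beta/2$ if $\beta<\infty$ and $\ell_0=\ell$ otherwise. By Kaplansky's theorem, (4.3) holds on $\mathcal A(\mathcal O_\ell)$, uniformly in $L$. So the states are equicontinuous on the unit ball for the strong topology, which is separable and metrizable there. A diagonal argument gives convergent subsequences. The limits obey (4.3) and hence are normal. Translation invariance is inherited from the tori.

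(ii) Let $A,B$ be local. The KMS function of $(A,B)$ on the torus is bounded by $\|A\|\|B\|$, and it is the Poisson integral of its boundary values. These converge pointwise to $\omega_\beta(A\tau_tB)$ and $\omega_\beta(\tau_t(B)A)$, which are continuous in $t$ by local normality. Dominated convergence gives the KMS condition. If the width of the strip is $L\to\infty$, it gives a bounded holomorphic extension to the upper half-plane, which is the ground state condition.

(iii) We use an argument of Borchers [Bo]. The GNS representation is locally normal, and its kernel is translation invariant. Let $A\in\mathcal A(\mathcal O)$ lie in the kernel and let $\overline{\mathcal O}\subset\mathcal O'$. Let $E\ne0$ be the central projection of $\mathcal A(\mathcal O')$ complementary to the kernel. For $A_j\in\mathcal A(\mathcal O)$ and small $x_j,x$,
$$E\,\alpha_{x_1}(A_1)\cdots\alpha_{x_k}(A_k)\,\alpha_x(A)=0 .$$
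On a large torus this identity extends to all $x_j,x$, by Proposition 3.1 and the edge-of-the-wedge theorem. The translates of $\mathcal A(\mathcal O)$ generate the whole field algebra $\mathcal M$, so $E\mathcal MA=0$. Since $\mathcal M$ is a factor, $A=0$. $\Box$

## 6 Lorentz invariance of the vacuum

A cubic torus has only a finite group of rotations. In this section we show that the full symmetry returns in the limit.

**Theorem 6.1** (Invariance of the vacuum). Every limit $\omega=\omega_\infty$ in Theorem 5.2 is Poincaré invariant. The energy-momentum spectrum in its GNS representation lies in the closed forward light cone.

Let $\langle\cdot\rangle_L:=S_\Gamma/Z_\Gamma$ for $\Gamma=L\mathbb Z^d$. By Proposition 4.1 (ii) we may assume that $\langle F\rangle_L\to\langle F\rangle$ for all Euclidean polynomials $F$.

By Lemma 4.3 the bound $|\langle\xi\rangle_L|\le C\nu(\xi)$ holds for measures and real-time polynomials, uniformly in $L$. Hence the limit is holomorphic on $\mathcal D$, and its boundary values are the real-time correlation functions $\omega(X):=\lim\omega_{L,L}(X)$. By Lemma 3.2 and (4.4) the exponential series converge uniformly in $L$. So these correlation functions determine $\omega$ on $\mathcal A$.

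The functional $\langle\cdot\rangle$ is invariant under translations and under signed permutations of the coordinates, and it is reflection positive. Let $\Psi(F)$ denote the vectors of its Osterwalder–Schrader Hilbert space, and let $\Omega=\Psi(1)$. Translations into the half-space act by the contractions $\mathsf T(x)=e^{-x^0\mathsf H-i\mathbf x\mathsf P}$.

### 6.1 Two bounds in infinite volume

**Lemma 6.2.** $\mathsf H\ge|\mathsf P_1|$.

**Proof.** By cubic symmetry we may use the reflection $\theta_1$, with $\mathsf H$ generating translations along $-e_1$ and $\mathsf P_1$ those along $e_0$. Take $\ell_0=\ell$ dyadic. For $a>0$ and real $b$, let $F_{a,b}$ be the translate of $F$ by $be_0-ae_1$. Hölder's inequality in the $e_1$-channel and Proposition 4.1 (ii) give, for large $L$,
$$|\langle\theta_1F\cdot F'_{a,b}\rangle_L|\le C\nu(F)\nu(F').$$
The same holds for $a=0$. The left side is an analytic form, by the proof of Lemma 4.3 (i). Thus $\Psi$ extends to measures and to real-time polynomials $X$, and
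$$(\Psi(X),e^{-a\mathsf H-ib\mathsf P_1}\Psi(X))=\lim_Lg_L(b),\qquad g_L(b):=\langle\theta_1X\cdot X_{a,b}\rangle_L .$$

For $b>0$ and for $b<0$, $g_L$ is a KMS function of the pair $\iota_1X$, $X_{a,0}$, taken in the two possible orders. It is therefore holomorphic for $0<|{\rm Re}\,b|<L$. By the Schwarz inequality on the boundary lines, it is bounded there uniformly in $a$ and $L$.

By Proposition 3.3 the two branches agree on ${\rm Re}\,b=0$, $|{\rm Im}\,b|<a$. So the limit extends to the strip $|{\rm Im}\,b|<a$, with a bound independent of $a$. By Theorem A.2,
$$\sup_{|t|<a}\,(\Psi(X),e^{-a\mathsf H+t\mathsf P_1}\Psi(X))<\infty,$$
the supremum being over both $t$ and $a$. Hence the spectral measure of $\Psi(X)$ is supported in $\mathsf H\ge|\mathsf P_1|$.

The vectors $\Psi(X)$ are the boundary values of the holomorphic function $z\mapsto\Psi(\delta_z)$. Their closed span therefore contains $\Psi(F)$ for time-separated $F$ in $(0,\ell)\times(-\ell/4,\ell/4)^{d-1}$. Since (2.2) converges absolutely, every polynomial supported in this set is a $\nu$-limit of time-separated ones. Finally, any polynomial in the half-space can be translated into this set if $\ell$ is large. Translations are injective and commute with the spectral projections, so the lemma follows. $\Box$

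**Lemma 6.3.** Let $\delta\le\frac12$ be dyadic. Let $f$ be supported in $0<x^0<\delta$ and, spatially, in a translate of a fixed bounded set. Then $\mathsf k(f)\Psi(F):=\Psi(\phi(f)F_{\delta e_0})$, where the subscript denotes translation, defines a bounded operator with
$$\|\mathsf k(f)\|\le C\delta^{1/2}|f|,\qquad|f|:=\sup_\tau\|f(\tau,\cdot)\|_2 .$$

**Proof.** Take $\ell_0=1$. Let $K$ be the operator (2.2) of $\phi(f)$ for the slab of width $\delta$. Let $F_1$ be the product of $1/\delta$ successive mirror images of $\phi(f)$ in such slabs. By Proposition 4.1 (ii),
$$\big(Z_\Gamma^{-\delta/L}\|K\|_{L/\delta}\big)^{1/\delta}=Z_\Gamma^{-1/L}\|K_0(F_1)\|_L\le C\nu(F_1).$$
In the trace defining $\nu(F_1)$, each slab of width $\delta$ contains $2^{d-1}$ fields. So (2.3) and Hölder's inequality give $\nu(F_1)\le(C\delta^{1/2}|f|)^{1/\delta}$.

Applying Hölder's inequality on the large torus and letting $L\to\infty$, we obtain
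$$(\Psi(F),(\mathsf k^*\mathsf k)^m\Psi(F))\le C_F\,(C\delta^{1/2}|f|)^{2m}.$$
Here $\mathsf k^*$ is the operator of the reflected test function. The iterated Schwarz inequality gives the claim. $\Box$

### 6.2 Angular momenta

Let $\mathsf L:=\sum_j(x_j^0\,\partial/\partial x_j^1-x_j^1\,\partial/\partial x_j^0)$, and let $\mathsf S_n$ be the $n$-point distribution of $\langle\cdot\rangle$.

**Lemma 6.4.** If $X$ is a real-time monomial of degree $n$, then $s\mapsto\omega(\Lambda_sX)$ is a linear combination of the functions $e^{ks}$ with $k\in4\mathbb Z$ and $|k|\le n$.

**Proof.** Fix test functions $g_j$ of the coordinates $x^2,\dots,x^{d-1}$. Let $\rho_\delta=\delta^{-2}\rho(\cdot/\delta)$ be a *radial* mollifier on $\mathbb R^2$, supported in the open disc of radius $\delta/2$. For $x\in(\mathbb R^2)^n$ put
$$u_\delta(x):=\Big\langle\prod_j\phi\big(\rho_\delta(\cdot-x_j)\otimes g_j\big)\Big\rangle .$$
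If $x_{j+1}^0-x_j^0>\delta$ for all $j$, then
$$u_\delta(x)=\big(\Omega,\mathsf k_1\mathsf T(x_2-x_1-\delta e_0)\,\mathsf k_2\cdots\mathsf k_n\Omega\big),\qquad\|\mathsf k_j\|\le C\delta^{-1},\tag{6.1}$$
by Lemma 6.3. The same formula holds with the coordinates $0$ and $1$ exchanged.

Call $x$ *generic* if $(x_i-x_j)\cdot(x_k-x_l)\ne0$ whenever $i\ne j$ and $k\ne l$. Then for every real $\alpha$ the points $R_\alpha x_j$ have distinct $0$-coordinates or distinct $1$-coordinates. By compactness, the gaps in one of these two coordinates exceed some $c>0$, uniformly in $\alpha$ and locally uniformly in $x$.

By Lemma 6.2, $\mathsf T(R_{is}y-\delta e_0)$ is a contraction when $y$ is real and $y^0e^{-|s|}>\delta$. So the two versions of (6.1) continue $\alpha\mapsto u_\delta(R_\alpha x)$ to vertical strips covering $|{\rm Im}\,\alpha|<\log(c/\delta)$. These continuations agree on overlaps, because they agree at real points. The resulting periodic function is bounded by $C\delta^{-n}$, so its $k$-th Fourier coefficient is $O(\delta^{|k|-n})$.

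Let $\delta\to0$. Since $\mathsf S_n$ is also invariant under $R_{\pi/2}$, we find
$$\prod_{k\in4\mathbb Z,\ |k|\le n}(\mathsf L-ik)\,\mathsf S_n=0\tag{6.2}$$
on the generic set.

Near any given spatial configuration, an open set of ordered times is generic. By holomorphy in the times and a partition of unity in space, (6.2) holds on $\mathcal D$. It therefore holds for the boundary values, where $i\mathsf L$ becomes the generator of the boosts. $\Box$

**Proof of Theorem 6.1.** Let $f$ be real and put $m_n(s):=\omega(\Lambda_s\phi(f)^{2n})$. By Lemma 6.4, $m_1$ is constant. If it is zero, all moments of positive order vanish. Otherwise $m_n\ge m_1^n>0$, and we let $d_n$ be the largest exponent occurring in $m_n$. Then
$$d_0=d_1=0,\qquad d_n\in4\mathbb Z,\qquad d_n\le2n .$$
The Schwarz inequality $m_n^2\le m_{n-1}m_{n+1}$ shows that $d_n$ is convex. If one increment were positive, all later increments would be at least $4$, contradicting $d_n\le2n$. Hence $d_n=0$ for all $n$.

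The same argument applies to the smallest exponent, so every $m_n$ is constant. The odd moments are then bounded in $s$, and by Lemma 6.4 they are constant too.

By polarization, the symmetrized correlation functions are boost invariant. Fields with disjoint supports in $x^1$ and sufficiently small supports in time commute. For such fields the correlation functions themselves are invariant. By uniqueness of boundary values, $\mathsf L\mathsf S_n=0$ wherever the $x_j^0$ are distinct and the $x_j^1$ are distinct.

By Lemma 6.2, the function (6.1) is real analytic on its convex domain. So $\mathsf Lu_\delta=0$ throughout that domain, and $\mathsf L\mathsf S_n=0$ at all distinct times. Taking boundary values, we conclude that $\omega$ is invariant under boosts along $e_1$.

The other axes are treated in the same way, so $\omega$ is Poincaré invariant. Its energy-momentum spectrum is Lorentz invariant and has nonnegative energy. It therefore lies in the closed forward light cone. $\Box$

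## 7 Construction of the $\phi^4_3$ model on flat tori

In this section we verify Definition 2.1 for $d=3$. A Hamiltonian cut-off singles out a time direction, and the main point is that the limit does not depend on it.

### 7.1 The regularized model

Let $V$ be a convex quartic form on $\mathbb R^N$, positive away from $0$, with fourth derivatives $V_{abcd}$. Let $M$ be a real symmetric matrix. Summing over repeated indices, set
$$Q_{ab}:=\tfrac16V_{acde}V_{bcde},\qquad q:=\tfrac1{48}V_{abij}V_{aide}V_{bjde}.$$

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. A *cut-off* $(R,e)$ consists of a dyadic number $R$ and a unit vector $e$. Its multiplier is $\chi_R:=\chi(|p_\perp|/2R)$, where $p_\perp$ is the component of the momentum orthogonal to $e$.

Put $D=(1-\Delta)^{1/2}$, and let $G_R$ be the kernel of $\chi_R^2D^{-2}$ on $\mathbb R^3$. With Wick ordering relative to $G_R(0)$, define
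$$V_R(\phi):=\ :\!V(\phi)\!:+\tfrac12:\!\phi\cdot\Big(M+Q\!\int\! G_R^3\Big)\phi\!:+\frac{{\rm tr}\,Q}8\int G_R^4-q\,(G_R^2*G_R^2*G_R^2)(0).$$
This polynomial depends neither on the torus nor on $e$.

On $\mathbb T=\mathbb R^3/\Gamma$ let $W$ be the Gaussian field with covariance $C:=\chi_R^2D^{-2}$. Set
$$S_\Gamma^{R,e}(F):=Z^0_\Gamma\ \mathbb E\big[F(W)\,e^{-\int_{\mathbb T}V_R(W)}\big],\qquad\log Z^0_\Gamma:=\frac{|\mathbb T|}2\sum_{\gamma\in\Gamma\setminus0}\int_0^\infty\frac{e^{-t-|\gamma|^2/4t}}{(4\pi t)^{3/2}}\,\frac{dt}t .$$

**Theorem 7.1.** The limit $S_\Gamma:=\lim_{R\to\infty}S_\Gamma^{R,e}$ exists, is independent of $e$, and defines a toroidal theory. Consequently Theorems 5.1, 5.2 and 6.1 hold for the $\phi^4_3$ model with any $N$, $V$ and $M$ as above.

Below, constants may depend on $\Gamma,V,M$, but not on the cut-off.

### 7.2 The variational functional

Let $\Pi_t:=\chi(D/t)$. Put $C_t:=D^{-2}\Pi_t$ for $1\le t\le R$, and interpolate linearly on $[R,2R]$ to $C_{2R}:=C$. Then $C_1=0$, and $\dot C_t\ge0$ is supported in $D\ge t/4$. For $t<R$, $\dot C_t$ is supported in $D\le t$ and *does not depend on the cut-off*.

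After the scaling $p=tp'$, the symbol $t^3\dot C_t$ and each of its derivatives are bounded in $L^1$. Thus, for every $k$,
$$|\dot C_t(x)|\lesssim(1+t|x|)^{-k},\qquad|C_t(x)|\lesssim t(1+t|x|)^{-1}.\tag{7.1}$$
These bounds hold on $\mathbb R^3$ and on $\mathbb T$. The first one also holds, with an extra factor $t^{1/2}$, for Hölder quotients of order $\frac12$ over distances less than $1/t$.

Let $J_t:=\dot C_t^{1/2}$ and $W_t:=\int_1^tJ_r\,d\mathsf B_r$, where $\mathsf B$ is a cylindrical Brownian motion on $L^2(\mathbb T;\mathbb R^N)$. From now on Wick ordering is relative to $C_t(0)$. Then
$$A_t:=\ :\!\nabla V(W_t)\!:\,,\qquad B_t:=\ :\!\nabla^2V(W_t)\!:$$
are martingales. We omit the index at $t=2R$, and integrals over $t$ run over $[1,2R]$. Put
$$Y:=\int\dot C_tA_t\,dt,\qquad\dot\gamma_t:=\mathbb E[B_t\,\dot C_tB_t]=3Q\int_{\mathbb T}\dot C_tC_t^2,\qquad\gamma:=\int\dot\gamma_t\,dt=Q\int_{\mathbb T}C^3 .$$

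For random fields write $(X,X'):=\mathbb E\int_{\mathbb T}X\cdot X'$ and $\|X\|_p^p:=\mathbb E\int_{\mathbb T}|X|^p$, and let
$$[X]_{\alpha,p}:=\|X\|_p+\sup_y|y|^{-\alpha}\|X(\cdot+y)-X\|_p .$$
Then $\|(1-\Pi_t)X\|_p\lesssim t^{-\alpha}[X]_{\alpha,p}$. For every $p<\infty$, (7.1) and hypercontractivity give
$$\|W_t\|_p\lesssim t^{1/2},\quad\|B_t\|_p\lesssim t,\quad\|\dot C_tA_t\|_p\lesssim t^{-3/2},\quad\|(1-\Pi_t)Y\|_p\lesssim t^{-1/2},\quad[Y]_{3/10,p}\lesssim1 .$$

**Lemma 7.2.** Write $V_R=\ :\!V\!:+\frac12:\!\phi\cdot(M_R+\gamma)\phi\!:+\,b_R$, and let
$$c_R:=-\tfrac12\int(A_t,\dot C_tA_t)\,dt+\tfrac12(Y,BY).$$
Then $M_R$ and $|\mathbb T|b_R+c_R$ converge to limits independent of $e$.

**Proof.** Wick's theorem gives
$$c_R/|\mathbb T|=-\frac{{\rm tr}\,Q}8\int_{\mathbb T}C^4+q\,(C^2*C^2*C^2)(0).$$
In the second term one uses the symmetry of the three double lines to remove the ordering of their scales.

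Write $C=G_R+r_R$ on the Voronoi cell of $0$. By (7.1), $|G_R(x)|\lesssim|x|^{-1}(1+|x|)^{-k}$, and $r_R$ is uniformly Hölder continuous. Both converge pointwise, $G_R$ away from $0$, to limits independent of $e$. By dominated convergence, so do
$$\int_{\mathbb T}C^3-\int G_R^3,\qquad\int_{\mathbb T}C^4-\int G_R^4-4r_R(0)\int G_R^3,$$
and the difference of the two triple convolutions. Near the origin the majorants are $|x|^{-2}$, $|x|^{-5/2}$, and $|x|^{-1}|y|^{-2}|x-y|^{-2}$ with its permutations.

Wick reordering produces convergent terms and the constant $\frac12r_R(0)\,{\rm tr}\,Q\int G_R^3$. The latter cancels the remaining divergence. $\Box$

**Lemma 7.3.** Let $F,F'$ be polynomials of degree at most $3$, with bounded coefficients, in a bounded number of fields $r^{-1/2}W_r$ with $r\ge s/8$. Let $\int|k(x)|(1+s|x|)^2dx\lesssim1$. Let $X$ be the component of $F\cdot(k*F')$ in the Wiener chaoses of order at least $2$. Then
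$$|(X,\Phi)|\lesssim s^{-\alpha}[\Phi]_{\alpha,p}\qquad\text{for }0<\alpha<1,\ p>1 .$$

**Proof.** Each term in the covariance of $X$ has at least two lines joining the two copies. So this covariance is $O((1+s|x|)^{-2})$. Together with hypercontractivity this gives $\|\Pi_\rho X\|_{p'}\lesssim\min(1,\rho/s)$. Decompose $\Phi=\sum_\rho(\Pi_{2\rho}-\Pi_\rho)\Phi$ over dyadic $\rho\ge1$, and sum $\min(1,\rho/s)\rho^{-\alpha}$. $\Box$

A *control* is a progressively measurable $u$ with $\int\|u_t\|_2^2dt<\infty$ such that $U:=\int J_tu_tdt$ satisfies $\|U\|_4<\infty$.

For dyadic $1\le s\le R$ write $U_s^<:=\Pi_{s/4}U$ and $U_s^>:=U-U_s^<$, and similarly for other fields. By the support of $J_t$, the field $U_s^<$ is determined at time $s$. Set $\delta W_s:=W_{2s}-W_s$ and $\delta B_s:=B_{2s}-B_s$, and define
$$\mathcal N_t[U]:=\sum_{s<t}(B_{2s\wedge t}-B_s)U_s^<,\qquad w_t:=u_t+J_t(A_t+\mathcal N_t[U]),$$
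$$\kappa:=1+\|U\|_4^4+\int\|w_t\|_2^2\,dt .$$

**Proposition 7.4.** For every control,
$$\mathbb E\!\int_{\mathbb T}\!V_R(W+U)+\tfrac12\!\int\!\|u_t\|_2^2dt=|\mathbb T|b_R+c_R+\mathbb E\!\int_{\mathbb T}\!V(U)+\tfrac12(U,M_RU)+\tfrac12\!\int\!\|w_t\|_2^2dt+\sum_s\mathcal E_s,\tag{7.2}$$
where $|\mathcal E_s|\lesssim s^{-1/10}\kappa^{17/18}$.

For fixed $s<R$, $\mathcal E_s$ is a polynomial of degree at most $3$ in $(U,Y)$, continuous in $L^{7/2}$. It depends on the cut-off only through $U$, $Y$ and $M_R$.

**Proof.** Expand
$$:\!V(W+U)\!:\ =\ :\!V(W)\!:+A\cdot U+\tfrac12U\cdot BU+W\cdot\nabla V(U)+V(U).$$
The martingale property gives $(A,U)=\int(A_t,J_tu_t)dt$ and
$$\tfrac12(U,BU)=\int(\mathcal N_t[U],J_tu_t)\,dt+\tfrac12\sum_s(U_s^>,\delta B_sU_s^>).$$
The last identity also applies to $Y$. Complete the square, use $(W,Y)=0$, and put $\Xi:=U+Y$. We obtain (7.2), where $\sum_s\mathcal E_s$ is the sum of
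$${\rm I}=\tfrac12\sum_s\big(\Xi_s^>,\delta B_s(\Xi_s^>-2Y_s^>)\big),\qquad{\rm II}=\sum_s\big(\delta W_s,\nabla V(U)-\nabla V(U_s^<)\big),$$
$${\rm III}=\int\big[(\dot\gamma_tW_t,\Xi)-(\dot C_tA_t,\mathcal N_t[\Xi])\big]dt,\qquad{\rm IV}=\tfrac12\int\big[(U,\dot\gamma_tU)-(\mathcal N_t[U],\dot C_t\mathcal N_t[U])\big]dt,$$
$${\rm V}=\sum_s\Big[(M_R\delta W_s,\Xi)+\int_1^{2s}\big(\dot\gamma_t(W_{2s}-W_{s\vee t}),\Xi\big)dt\Big].$$
In III and IV the interval $[s,2s]$ is assigned to $\mathcal E_s$. The last assertions of the proposition follow from these formulas and Hölder's inequality.

*Regularity.* We have $\Xi=\int J_tw_tdt-\int\dot C_t\mathcal N_t[U]dt$. Since $C\le D^{-2}$, the first term has $H^1$ norm at most $\kappa^{1/2}$. For the second, use $\|\mathcal N_t[U]\|_2\lesssim t\|U\|_4$ and $\|D^\alpha\dot C_t\|\lesssim t^{\alpha-3}$ for $\alpha\le1$. Hence $[\Xi]_{9/10,2}\lesssim\kappa^{1/2}$. Interpolation with $\|\Xi\|_4\lesssim\kappa^{1/4}$ gives
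$$[\Xi]_{7/10,\,9/4}\lesssim\kappa^{4/9},\qquad[U]_{3/10,\,3}\lesssim\kappa^{1/3}.\tag{7.3}$$

*Term I.* By (7.3), the $s$-th summand is $O(s^{-1/5}\kappa^{8/9})$.

*Term II.* Write
$$\nabla V(U)-\nabla V(U^<_s)=\nabla^2V(U)(\Xi_s^>-Y_s^>)+O\big(|U_s^>|^2(|U|+|U_s^<|)\big).$$
The remainder contributes $O(s^{1/2-3/5}\kappa^{11/12})$, and $\Xi_s^>$ contributes $O(s^{1/2-7/10}\kappa^{17/18})$.

Next, $Y_s^>=\int_{t\ge s/8}(1-\Pi_{s/4})\dot C_tA_tdt$. The product of its integrand with $\delta W_s$ lies in the second and fourth chaoses. Lemma 7.3 applies to this product with the prefactor $s^{1/2}t^{-3/2}$, whose integral over $t\ge s/8$ is bounded. So this part is
$$O\big(s^{-3/10}[\nabla^2V(U)]_{3/10,\,12/7}\big)=O(s^{-3/10}\kappa^{7/12}).$$

*Term III.* Since $\|\mathcal N_t[\Xi]-B_t\Xi\|_2\lesssim t^{3/10}\kappa^{4/9}$, replacing $\mathcal N_t[\Xi]$ by $B_t\Xi$ changes the integrand by $O(t^{-6/5}\kappa^{4/9})$. By Lemma 7.3, the third and fifth chaos components of $B_t\,\dot C_tA_t$ contribute the same order.

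The first chaos component is $\sigma_t*W_t$, where $\sigma_t=3Q\dot C_tC_t^2$ has integral $\dot\gamma_t$. What is left is therefore bounded by
$$\int|\sigma_t(y)|\,\|W_t\|_2\,\|\Xi(\cdot+y)-\Xi\|_2\,dy\lesssim t^{-6/5}\kappa^{4/9}.$$

*Term IV.* Since $\|\mathcal N_t[U]-B_tU\|_2\lesssim t^{7/10}\kappa^{1/3}$, replacing $\mathcal N_t[U]$ by $B_tU$ costs $O(t^{-13/10}\kappa^{2/3})$. By (7.1) and (7.3), moving $U$ out of the convolution with $\dot C_t$ costs the same. There remains $(B_t\,\dot C_tB_t-\dot\gamma_t,\,U\otimes U)$, which has the same bound by Lemma 7.3.

*Term V.* The increments of $W$ which occur are supported in $D\ge s/4$, and $|\dot\gamma_t|\lesssim1/t$. So the $s$-th summand is $O((1+\log s)s^{-1/5}\kappa^{4/9})$. $\Box$

### 7.3 Removal of the cut-off

**Proposition 7.5.** For real $f\in L^2(\mathbb T;\mathbb R^N)$, the quantity
$$I_{R,e}(f):=-\log\mathbb E\,e^{W(f)-\int V_R(W)}$$
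has a finite limit as $R\to\infty$, independent of $e$. Moreover $I_{R,e}(f)\ge-c(1+\|f\|_2^{4/3})$.

**Proof.** By Theorem A.3, $I_{R,e}(f)$ is the infimum over controls of (7.2) minus $(f,U)$. By Lemma 7.2 and Proposition 7.4, (7.2) is at least $\kappa/c-c$. This gives the lower bound.

We now transfer a control $u$ from one cut-off $(R,e)$ to another $(R',e')$. Primes denote the objects of the second cut-off, built from the same Brownian motion.

Let $k_\rho$ be convolution with $\rho^3k(\rho x)$, where $k$ is an even Schwartz probability density whose Fourier transform is supported in the unit ball. Assume $1\le\rho\le\min(R,R')/8$. Then $k_\rho J_t=k_\rho J_t'$, and both vanish for $t>8\rho$.

Let $\tilde{\mathcal N}'_t$ be obtained from $\mathcal N'_t$ by replacing each coefficient $B'_{2s\wedge t}-B'_s$ with zero at the points where its modulus exceeds $s^{3/2}$. Chebyshev's inequality gives
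$$\|\tilde{\mathcal N}'_t[U']\|_4\lesssim t^{3/2}\|U'\|_4,\qquad\|(\mathcal N'_t-\tilde{\mathcal N}'_t)[U']\|_2\lesssim t^{1/2}\|U'\|_4 .$$
Define $u'$ recursively on dyadic intervals by
$$u'_t:=1_{t\le8\rho}\,k_\rho u_t-(1-k_\rho)J'_t\big(A'_t+\tilde{\mathcal N}'_t[U']\big).$$

The factor $1-k_\rho$ improves the bounds on $\dot C'_t$ in $L^4$, and on $J'_t$ in $L^2$, by $\min(1,t/\rho)$. Hence
$$\|U'-k_\rho U\|_4\lesssim\rho^{-1/2}(1+\|U'\|_4).\tag{7.4}$$
Furthermore,
$$w'_t=1_{t\le8\rho}\,k_\rho\big(w_t+J_t\mathcal N_t[U'-U]\big)+(1-k_\rho)J'_t(\mathcal N'_t-\tilde{\mathcal N}'_t)[U'],$$
and so
$$\Big(\int\|w'_t\|_2^2dt\Big)^{1/2}\le\Big(\int\|w_t\|_2^2dt\Big)^{1/2}+c\sqrt{\log8\rho}\,\|U'-U\|_3+c\rho^{-1/2}\|U'\|_4 .\tag{7.5}$$

First take $u=0$ and a fixed large $\rho$. Then $\kappa'$ is bounded, so $I_{R',e'}(f)$ is bounded above, uniformly in the cut-off. Consequently almost minimizing controls have uniformly bounded $\kappa$.

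Now let $u$ be almost minimizing, and let $\rho=\min(R,R')/8\to\infty$. By (7.3) and (7.4), $\|U'\|_4\lesssim1$ and $\|U'-U\|_3\lesssim\rho^{-3/10}$. Thus $U'-U\to0$ in $L^{7/2}$. Also $\|Y'-Y\|_4\lesssim\rho^{-1/2}$.

By (7.5), the term of (7.2) containing $w$ increases by at most $o(1)$. By Proposition 7.4, $\sum_s(\mathcal E'_s-\mathcal E_s)\to0$. Finally, (7.4) and the convexity of $V$ give
$$\mathbb E\int V(U')\le\mathbb E\int V(k_\rho U)+o(1)\le\mathbb E\int V(U)+o(1).$$
Together with Lemma 7.2 this yields $I_{R',e'}(f)\le I_{R,e}(f)+o(1)$. Exchanging the two cut-offs completes the proof. $\Box$

### 7.4 The limiting Hamiltonians

**Proof of Theorem 7.1.** By Proposition 7.5 the Laplace transforms converge and are bounded on bounded subsets of $L^2$. So all moments converge, to distributions which do not depend on $e$. The regularized model is covariant under simultaneous orthogonal transformations of $\Gamma$ and $e$. Hence Definition 2.1 (i) holds.

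Fix $\Sigma$, take $e=e_0$, and let $\Gamma=\Sigma+\mathbb Zy$. The terms $\gamma\in\Sigma$ in $\log Z^0_\Gamma$ sum to $-y^0E_\Sigma$, where $E_\Sigma$ depends only on $\Sigma$. By Poisson summation, the other terms give $\log{\rm Tr}\,e^{-y^0H_0-i\mathbf yP}$ for one free field of mass $1$ on $\mathbb R^2/\Sigma$. For $N$ components the factor $Z^0_\Gamma$ in the definition of $S_\Gamma^{R,e}$ is taken once for each component.

On the Fock space of the $N$ free fields, let $\phi_R:=\chi_R\phi$ and
$$H_R:=H_0+NE_\Sigma+\int_{\mathbb R^2/\Sigma}V_R(\phi_R(\mathbf x))\,d\mathbf x .$$
Only finitely many oscillators interact. The Feynman–Kac formula shows that $S_\Gamma^{R,e}$ is given by (2.1) with $H_R$, $P$ and $\phi_R$.

The traces of $e^{-\beta H_R}$ converge to positive limits for all $\beta>0$. Therefore $\inf\sigma(H_R)$ is bounded, and the ordered eigenvalues satisfy $e^{-\beta E_k^R}\le c_\beta/k$.

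Let $h$ be real with $\|h\|_2\le1$, and take $y=e_0$. Adding $-\int_0^1\phi(\tau,h)^2d\tau$ to the action lowers (7.2) by at most $c(1+\|U\|_2^2)$. By Theorem A.3 and Proposition 7.4,
$${\rm Tr}\,e^{-(H_R-\phi_R(h)^2)}\le c .$$
Thus $\phi_R(h)^2\le H_R+\log c$, uniformly in $R$.

The functions $\mathbf y\mapsto{\rm Tr}\,e^{-H_R-i\mathbf yP}$ converge boundedly, hence in $L^2(\mathbb R^2/\Sigma)$. Their Fourier coefficients are the traces in the momentum sectors, so these converge in $\ell^2$. It follows that eigenvectors of bounded energy have momenta in a finite set independent of $R$.

Identify the Fock spaces with $\ell^2$ by means of ordered joint eigenbases. Pass to a subsequence along which

- each $E_k^R$ converges in $(-\infty,\infty]$;
- the momenta converge whenever the limiting energy is finite;
- the operators $\phi_R(h)\hat H_R^{-1/2}$ converge weakly for all $h$.

Let $\mathcal H_\Sigma$ be spanned by the basis vectors of finite limiting energy. The limits define $H$, $P$ and $\phi(h)$ satisfying Definition 2.1 (ii).

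The operators $e^{-\tau H_R-i\mathbf xP}$ converge in trace norm for $\tau>0$. So the traces of the integrands in (2.2) converge, and they are dominated by (2.3), uniformly in $R$. This proves Definition 2.1 (iii). $\Box$

**Remark 7.6.** The infinite volume theories are not Gaussian. Let $\mu_\Gamma$ be the probability measure with moments $S_\Gamma/Z_\Gamma$. It has exponential moments, so polynomials are dense in its $L^p$ spaces.

Hölder's inequality gives $\nu(F)\le C\|F\|_{L^8(\mu_{\Gamma_0})}$. By Proposition 4.1 (ii), every limit measure therefore has, on $\mathcal B$, a density in $L^{8/7}(\mu_{\Gamma_0})$. By Proposition 7.5, its Laplace transform in any direction supported in $\mathcal B$ grows at most like $\exp(c|s|^{4/3})$. A Gaussian limit would thus be concentrated on a single constant function.

This is impossible. Passing to the limit along almost minimizing controls shows that under $\mu_{\Gamma_0}$ the field is the sum of a free field and an $L^4$ function. It is therefore almost surely not constant on $\mathcal B$.

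## A Quoted results

The first result is a case of the cross theorem of Siciak and Zahariuta [JP, Theorem 5.4.1].

**Theorem A.1.** Let $f:(0,\infty)^m\to\mathbb C$. Suppose that in each variable, for all positive values of the others, $f$ extends holomorphically to $\mathbb C\setminus(-\infty,0]$. Then $f$ extends holomorphically to $\{\lambda\mid\sum_k|\arg\lambda_k|<\pi\}$.

The second is due to Lévy and Raikov [Lu, Theorem 7.1.1].

**Theorem A.2.** Let $m$ be a finite positive measure on $\mathbb R$. Suppose that its Fourier transform, restricted to a real neighbourhood of $0$, extends holomorphically to a neighbourhood of the segment $i(-a,a)$. Then $\int e^{bp}\,dm(p)<\infty$ for $|b|<a$, and the integral represents the extension.

The third is the weak form of the variational formula of Föllmer and of Boué and Dupuis [Fö, BD, Le]. It follows from Gibbs' variational principle, Girsanov's theorem and martingale representation, all of which hold for countably many independent Brownian motions.

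**Theorem A.3.** In the setting of Subsection 7.2, let $\mathcal V$ be continuous on $L^4(\mathbb T;\mathbb R^N)$, and suppose that for some $c>0$
$$c^{-1}\|\phi\|_{L^4}^4-c\le\mathcal V(\phi)\le c\,(1+\|\phi\|_{L^4}^4).$$
Then
$$-\log\mathbb E\,e^{-\mathcal V(W)}=\inf\Big\{\mathbb E\,\mathcal V(W+U)+\tfrac12\int\|u_t\|_2^2\,dt\Big\}.$$
The infimum runs over controls on all filtered probability spaces carrying $\mathsf B$. The amount by which a control exceeds the infimum bounds the relative entropy of the law of $W+U$ with respect to the normalized measure $e^{-\mathcal V}\,d{\rm Law}(W)$.

## References

[AK] S. Albeverio, S. Kusuoka, Construction of a non-Gaussian and rotation-invariant $\Phi^4$-measure and associated flow on $\mathbb R^3$ through stochastic quantization, arXiv:2102.08040.

[BG] N. Barashkov, M. Gubinelli, A variational method for $\Phi^4_3$, Duke Math. J. 169 (2020).

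[BGu] N. Barashkov, T. S. Gunaratnam, The Markov property for $\varphi^4_3$ on the cylinder, preprint (2025).

[Bo] H.-J. Borchers, A remark on a theorem of B. Misra, Commun. Math. Phys. 4 (1967).

[BD] M. Boué, P. Dupuis, A variational representation for certain functionals of Brownian motion, Ann. Probab. 26 (1998).

[BEG] J. Bros, H. Epstein, V. Glaser, On the connection between analyticity and Lorentz covariance of Wightman functions, Commun. Math. Phys. 6 (1967).

[BJ] D. Buchholz, P. Junglas, On the existence of equilibrium states in local quantum field theory, Commun. Math. Phys. 121 (1989).

[Ca] H. Casini, Wedge reflection positivity, J. Phys. A 44 (2011).

[DF] W. Driessler, J. Fröhlich, The reconstruction of local observable algebras from the Euclidean Green's functions of relativistic quantum field theory, Ann. Inst. H. Poincaré A 27 (1977).

[DHYZ] P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.

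[EO] J.-P. Eckmann, K. Osterwalder, On the uniqueness of the Hamiltonian and of the representation of the CCR for the quartic boson interaction in three dimensions, Helv. Phys. Acta 44 (1971).

[FO] J. Feldman, K. Osterwalder, The Wightman axioms and the mass gap for weakly coupled $(\phi^4)_3$ quantum field theories, Ann. Phys. 97 (1976).

[Fö] H. Föllmer, An entropy approach to the time reversal of diffusion processes, Lecture Notes in Control and Inform. Sci. 69, Springer (1985).

[FILS] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. 62 (1978).

[GeJ] C. Gérard, C. D. Jäkel, Thermal quantum fields without cut-offs in 1+1 space-time dimensions, J. Funct. Anal. 220 (2005).

[Gla] V. Glaser, On the equivalence of the Euclidean and Wightman formulation of field theory, Commun. Math. Phys. 37 (1974).

[G] J. Glimm, Boson fields with the $:\!\Phi^4\!:$ interaction in three dimensions, Commun. Math. Phys. 10 (1968).

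[GJ] J. Glimm, A. Jaffe, The $\lambda(\phi^4)_2$ quantum field theory without cutoffs II, Ann. of Math. 91 (1970).

[GH] M. Gubinelli, M. Hofmanová, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, Commun. Math. Phys. 384 (2021).

[HO] E. P. Heifets, E. P. Osipov, The energy-momentum spectrum in the $P(\varphi)_2$ quantum field theory, Commun. Math. Phys. 56 (1977).

[H-K] R. Høegh-Krohn, Relativistic quantum statistical mechanics in two-dimensional space-time, Commun. Math. Phys. 38 (1974).

[JP] M. Jarnicki, P. Pflug, *Separately Analytic Functions*, European Mathematical Society (2011).

[KL] A. Klein, L. Landau, Stochastic processes associated with KMS states, J. Funct. Anal. 42 (1981).

[KS] M. Kontsevich, G. Segal, Wick rotation and the positivity of energy in quantum field theory, Quart. J. Math. 72 (2021).

[La] N. Lashkari, Constraining quantum fields using modular theory, J. High Energy Phys. (2019).

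[Le] J. Lehec, Representation formula for the entropy and functional inequalities, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).

[Lu] E. Lukacs, *Characteristic Functions*, 2nd ed., Griffin (1970).

[MS] J. Magnen, R. Sénéor, The infinite volume limit of the $\phi^4_3$ model, Ann. Inst. H. Poincaré A 24 (1976).

[Na] O. Nachtmann, Positivity constraints for anomalous dimensions, Nucl. Phys. B 63 (1973).

[SS] E. Seiler, B. Simon, Nelson's symmetry and all that in the Yukawa$_2$ and $(\phi^4)_3$ field theories, Ann. Phys. 97 (1976).
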